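\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\oq}{\omega^{(q)}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{On Almost Periodicity in Time for the Quasi-Periodic Benjamin--Ono Equation}
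\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Benjamin--Ono equation
$$
\partial_t u=\partial_x\bigl(|D|u-u^2\bigr),\qquad u(0,x)=U(\omega x),
$$
where $U$ is a function on $\T^\nu$ and $\omega$ is Diophantine. We show that the solution is almost periodic in time and space if $U$ is small in a norm involving finitely many derivatives. This is the Benjamin--Ono version of Deift's conjecture for small quasi-periodic data. The same holds on an open set of smooth data which contains all smooth periodic functions, of any size. On this set the flow is linear in coordinates $\zeta_n$, and the numbers $|\zeta_n|^2$ are the lengths of the spectral gaps of the Lax operator. For small data, these coordinates and the Fourier coefficients of $U$ control each other with no loss in the exponential rate of decay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of the Main Results}\label{sec.1}

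Fifty years ago McKean and Trubowitz \cite{MT} proved that smooth periodic data evolve almost periodically under the KdV flow. Deift \cite{De} conjectured that almost periodic data do the same. For the Benjamin--Ono equation
\begin{equation}\label{eq:BO}
\partial_t u=\partial_x\bigl(|D|u-u^2\bigr),\qquad D=-i\partial_x,\quad x\in\R,
\end{equation}
the periodic theorem is recent and is due to G\'erard and Kappeler \cite{GK}. For data with two or more incommensurate frequencies, the following questions have remained open.

\smallskip

\textsc{Problem 1}\quad\textit{Does a quasi-periodic function, such as $c_1\cos x+c_2\cos(\sqrt2\,x)$, generate a solution of \eqref{eq:BO} which is almost periodic in time?}

\smallskip

\textsc{Problem 2}\quad\textit{Do the Fourier coefficients of the solution keep their rate of decay, uniformly for all time?}

\smallskip

\textsc{Problem 3}\quad\textit{What is the spectrum of the Lax operator, and which spectral data determine the solution?}

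\smallskip

Two comments will put these questions in perspective.

$(1)$ For KdV the first question has a positive answer for small analytic data with Diophantine frequencies, by the work of Binder, Damanik, Goldstein and Luki\'c \cite{BDGL}. For unrestricted almost periodic data Deift's conjecture is false \cite{CKV,LP}.

$(2)$ The Lax operator of \eqref{eq:BO} is nonlocal. The transfer matrices, Dirichlet data and theory of reflectionless potentials used for KdV are not available for it.

\bigskip

We now formulate our results. Let $\nu\ge2$ and $\T^\nu=(\R/2\pi\Z)^\nu$. For $n\in\Z^\nu$ set $|n|=\sum|n_j|$ and $\jb n=1+|n|$. Fix $\omega\in\R^\nu$ with
\begin{equation}\label{eq:dioph}
|n\omega|\ge a_0|n|^{-b_0},\qquad n\in\Z^\nu\setminus\{0\},
\end{equation}
where $n\omega=\sum n_j\omega_j$, $0<a_0<1$, and $b_0\ge\nu-1$ is an integer. Set
$$
\tau=b_0+1,\qquad \sigma=3\tau+3,\qquad I=\{n\in\Z^\nu:n\omega\ge0\},\qquad I_+=I\setminus\{0\}.
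$$
For a sequence $c$ on a subset of $\Z^\nu$ and $\kappa,s\ge0$, let
$$
\|c\|_{\kappa,s}=\sum_n e^{\kappa|n|}\jb n^s|c(n)|,\qquad \|c\|_s=\|c\|_{0,s}.
$$
The same norms are used for $U(\theta)=\sum c(n)e^{in\theta}$. Let $\fh$ be the space of complex sequences $\zeta=(\zeta_n)_{n\in I_+}$ with $\|\zeta\|_\sigma<\infty$. Let $\cS\subset\fh$ be the Fr\'echet space of those with $\|\zeta\|_s<\infty$ for all $s$. We write $C_0^r$ for the real $C^r$ functions on $\T^\nu$ with mean zero.

By a solution of \eqref{eq:BO} we mean a function $u(t,x)=U(t,\omega x)$, where $t\mapsto U(t)$ is continuous into $C^1(\T^\nu;\R)$ and the Fourier coefficients obey
\begin{equation}\label{eq:BOF}
c(t,n)=c(0,n)+i\,n\omega\int_0^t\Bigl(|n\omega|\,c(t',n)-\sum_m c(t',m)c(t',n-m)\Bigr)dt'.
\end{equation}
Solutions are determined by their initial data; see Lemma~\ref{lem:unique}. For $\zeta\in\fh$ set
\begin{equation}\label{eq:Omega}
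\Omega_n=(n\omega)^2-2\sum_{m\in I_+}\min(n\omega,m\omega)\,|\zeta_m|^2,\qquad n\in I_+.
\end{equation}

\begin{thma}
There is a continuous injective map $\Psi:\fh\to C_0^{\tau+1}$ with the following properties.

$(a)$ For every $\zeta\in\fh$, the solution of \eqref{eq:BO} with $U(0)=\Psi(\zeta)$ is given for all $t\in\R$ by
$$
U(t)=\Psi\bigl((e^{it\Omega_n}\zeta_n)_{n\in I_+}\bigr).
$$

$(b)$ The function $u(t,x)=U(t,\omega x)$ is Bohr almost periodic on $\R^2$. The curve $t\mapsto U(t)$ is almost periodic in $C^{\tau+1}_0$, and in $C_0^\infty$ if $\zeta\in\cS$.

$(c)$ The set $\cU=\Psi(\cS)$ is open in $C_0^\infty$, and $\Psi:\cS\to\cU$ is a homeomorphism. In fact, for each $U^0\in\cU$ there is $\ve>0$ such that $\cU$ contains every $U\in C_0^\infty$ with $\|U-U^0\|_\sigma<\ve$.

$(d)$ The set $\cU$ contains $v(m\theta)$ for every $m\in\Z^\nu\setminus\{0\}$ and every smooth real function $v$ on $\T$ with mean zero.
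\end{thma}

Theorem C below identifies $|\zeta_n|^2$ as the length of a spectral gap. The next theorem compares the gaps with the Fourier coefficients.

\begin{thmb}
Let $s\ge1$ be an integer. There are $\ve_0,C>0$, depending only on $s,\omega,a_0,b_0$, such that the following statements hold for every $\kappa\ge0$.

$(1)$ If $U$ is real, has mean zero and obeys $\|U\|_{\kappa,s+2\sigma}\le\ve_0$, then $U=\Psi(\zeta)$ with $\|\zeta\|_{\kappa,s+\sigma}\le C\|U\|_{\kappa,s+2\sigma}$.

$(2)$ If $\|\zeta\|_{\kappa,s+\sigma}\le C\ve_0$, then $\|\Psi(\zeta)\|_{\kappa,s}\le C\|\zeta\|_{\kappa,s+\sigma}$.

$(3)$ If $U(0)$ is as in $(1)$, then the solution is almost periodic in time and space, and
$$
\sup_{t\in\R}\|U(t)\|_{\kappa,s}\le C^2\|U(0)\|_{\kappa,s+2\sigma}.
$$
\end{thmb}

\begin{remark}
$(1)$ With $\kappa=0$, Theorem B applies to data of finite smoothness. With $\kappa>0$, it shows that the solution stays bounded in the initial complex strip for all time.

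$(2)$ By parts $(c)$ and $(d)$ of Theorem A, Problem 1 has a positive answer for every $c_1\in\R$, provided $|c_2|<\ve(c_1)$. No smallness is imposed on $\zeta$ in Theorem A. In particular, every rapidly decaying sequence of gap lengths occurs.

$(3)$ The mean zero condition is a normalization. If $u$ solves \eqref{eq:BO}, so does $c+u(t,x-2ct)$.

$(4)$ We do not know whether $\cU=C_0^\infty$. Problems 1--3 remain open for general large data.
\end{remark}

Special quasi-periodic solutions of \eqref{eq:BO}, with finitely many phases, were found by Satsuma and Ishimori \cite{SI} and by Dobrokhotov and Krichever \cite{DK}. For the Cauchy problem with quasi-periodic data, local well-posedness is studied in \cite{AA,Pa,Sc}. Wang \cite{Wa} treats long time intervals and names the apparent lack of a gap structure as an obstacle to a global theory. None of these papers on the Cauchy problem gives almost periodicity in time. Positive results on Deift's problem for other equations, such as the Toda lattice \cite{LYZZ} and the defocusing mKdV equation \cite{LL}, concern local Lax operators.

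Our strategy comes from the work of Damanik and Goldstein \cite{DG1} on the quasi-periodic Schr\"odinger equation, which they applied to KdV in \cite{DG2}. \emph{One localizes the eigenvectors of the dual matrix on the frequency lattice, and one shows that the gaps, which are conserved, and the Fourier coefficients, which are not, bound each other.} The Lax operator of \eqref{eq:BO} goes back to \cite{BK,Na}. It is the compression of $D-u$ to nonnegative frequencies. For $U=\sum c(n)e^{in\theta}$ the dual matrix is therefore
\begin{equation}\label{eq:dual}
L_U(m,n)=m\omega\,\delta_{mn}-c(m-n),\qquad m,n\in I.
\end{equation}
It defines a self-adjoint operator in $\ell^2(I)$. For $\zeta\in\fh$ set
$$
\lambda_n=n\omega-\sum_{m\omega>n\omega}|\zeta_m|^2\quad(n\in I),\qquad \lambda_n^-=\lambda_n-|\zeta_n|^2\quad(n\in I_+).
$$

\begin{thmc}
Let $\zeta\in\fh$ and $U=\Psi(\zeta)$.

$(1)$ There is an orthonormal basis $(\varphi_n)_{n\in I}$ of $\ell^2(I)$ with $L_U\varphi_n=\lambda_n\varphi_n$. If $\zeta\in\cS$, then $|\varphi_n(m)|\le C_s\jb{m-n}^{-s}$ for every $s$, with $C_s$ independent of $m,n$.

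$(2)$ We have
$$
\spec L_U=[\lambda_0,\infty)\setminus\bigcup_{n\in I_+}(\lambda_n^-,\lambda_n).
$$
For $n\in I_+$, the interval $[\lambda_n^-,\lambda_n]$ consists of those $E$ for which $\spec L_U\cap(-\infty,E]$ has Lebesgue measure $n\omega$.
\end{thmc}

We describe the proofs briefly. In \cite{DG1}, resonances are resolved with the help of an ordering of two resonant levels, which comes from a reflection symmetry. The matrix \eqref{eq:dual} has no such symmetry, and its boundary $n\omega=0$ causes discontinuities on a dense set. What replaces the reflection is the shift. For periodic potentials it forces an ordering of all levels at once, $\lambda_\xi-\lambda_\eta\ge\xi-\eta$ for $\xi>\eta$; see \cite{GK}. \emph{Thus the perturbed divisors are never smaller than the unperturbed ones.} We turn this fact into a closed quadratic inequality for the tails of the eigenvectors, whose constants do not depend on the period. This bounds the gaps by the Fourier coefficients.

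For the converse we apply the Schur complement formula at the boundary site $n=0$. It expresses the jump of the eigenfunctions across each gap through $\zeta$ alone. \emph{The resulting linear system involves only the order of the gaps, and it remains meaningful when they are dense.} For small $\zeta$ its Neumann series is a sum over trajectories, as in \cite{DG1}. For large $\zeta$ we solve it with an energy identity.

Several other ideas are borrowed. Rational approximation of $\omega$, with distances measured in a quotient of $\Z^\nu$, is taken from Damanik, Goldstein and Luki\'c \cite{DGL}. The use of separated or monotone diagonal entries to prove localization goes back to \cite{BLS,Cr,Po}; see also \cite{JK}. The cutoff argument of Lemma~\ref{lem:apriori} is modeled on the paradifferential alternative to Newton's scheme \cite{Ho,AS}. The linear system is a discrete relative of the inverse scattering equations of Fokas and Ablowitz \cite{FA}. Apart from textbook facts, the only results we use without proof are those on the periodic equation listed in Theorem~\ref{th:GK}.

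The paper is organized as follows. Section~\ref{sec.2} contains the general matrix estimate and makes no reference to \eqref{eq:BO}. In Section~\ref{sec.3} we apply it to periodic potentials. Section~\ref{sec.4} constructs $\Psi$, and Section~\ref{sec.5} lets the period tend to infinity. Theorems C, A and B are proved in Section~\ref{sec.6}.

\section{A General Multi-Scale Estimate for Matrices with Ordered Eigenvalues}\label{sec.2}

Let $\Ga\ne\{0\}$ be a countable subgroup of $\R$ and $\Ga^+=\Ga\cap[0,\infty)$. Let $\ell:\Ga\to\{0,1,2,\dots\}$ be even and subadditive, and let it vanish only at $0$. For $\xi\in\Ga$ write $\jb\xi=1+\ell(\xi)$. We assume that, with some $a>0$,
\begin{equation}\label{eq:length}
a\jb\xi^{-\tau}\le|\xi|\le a^{-1}\jb\xi,\qquad \xi\in\Ga\setminus\{0\}.
\end{equation}
\emph{In Sections~\ref{sec.2} and \ref{sec.3}, constants depend only on $a$, $\tau$ and their subscripts. They do not depend on $\Ga$, $\ell$ or $\kappa$.}

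For a sequence $c$ on $\Ga$ and a matrix $A$ on $\Ga^+$, set
$$
\|c\|_{\kappa,s}=\sum_{\eta}e^{\kappa\ell(\eta)}\jb\eta^s|c(\eta)|,\qquad
\|A\|_{\kappa,s}=\sum_{\eta}e^{\kappa\ell(\eta)}\jb\eta^s\sup_{\xi-\xi'=\eta}|A(\xi,\xi')|.
$$
In this section $\kappa\ge0$ is fixed, and we write $|A|_s=\|A\|_{\kappa,s}$. These are Banach algebra norms. They are invariant under $A\mapsto A^*$ and dominate the operator norm.

Denote by $A_{\le N}$, $A_{>N}$, $A_{(N,N']}$ the matrices which retain only the entries with $\ell(\xi-\xi')$ in the indicated range. Let $A^\circ=A_{>0}$ be the off-diagonal part. By subadditivity,
\begin{equation}\label{eq:tails}
|(AB)_{>N+N'}|_0\le|A_{>N}|_0|B|_0+|A|_0|B_{>N'}|_0.
\end{equation}

\begin{defi}
A real diagonal matrix $\La=\diag(\lambda_\xi)_{\xi\in\Ga^+}$ is called ordered if $\lambda_\xi-\xi$ is a bounded nondecreasing function of $\xi$.
\end{defi}

We write $[\La,A]$ for the matrix with entries $(\lambda_\xi-\lambda_{\xi'})A(\xi,\xi')$. If $\La$ is ordered, then $|\lambda_\xi-\lambda_{\xi'}|\ge|\xi-\xi'|$. Hence
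\begin{equation}\label{eq:divide}
|A_{(N,N']}|_0\le a^{-1}(1+N')^\tau\,\bigl|[\La,A]_{(N,N']}\bigr|_0,\qquad 0\le N<N'.
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $\La$ be ordered, let $V=V^*$ obey $|V|_0\le1$, and let $X$ be unitary with $|X|_0\le2$. Assume that $[\La,X]=VX$. Then, for $s\ge2$,
\begin{equation}\label{eq:apriori}
|X^\circ|_s\le C_s\bigl(|V|_{s+\tau}+|X^\circ|_{\tau+1}|X^\circ|_{s-1}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $N\ge1$. Set $x=|X_{>N}|_0$, $v=|V_{>N}|_0$ and $Y=X_{\le2N}$. Truncation commutes with $[\La,\cdot\,]$. So $R:=[\La,Y]-VY$ can be written in two ways,
$$
R=(VX)_{\le2N}-VY=VX_{>2N}-(VX)_{>2N}.
$$
By \eqref{eq:tails}, the first expression gives $|R_{>3N}|_0\le2v$, and the second gives $|R|_0\le2v+2x$.

Let $Z=Y^*X$. Since $[\La,Y^*]=-Y^*V-R^*$, we have
$$
[\La,Z]=[\La,Y^*]X+Y^*VX=-R^*X.
$$
By \eqref{eq:tails} and $x\le2$, we get $|(R^*X)_{>4N}|_0\le4v+(2v+2x)x\le8v+2x^2$. Now \eqref{eq:divide} yields
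\begin{equation}\label{eq:Z}
|Z_{(4N,14N]}|_0\le CN^\tau(v+x^2).
\end{equation}

Write $X=YZ+(1-YY^*)X$. The matrix $(YZ)_{(6N,12N]}$ depends only on $Y$ and $Z_{(4N,14N]}$. The matrix $1-YY^*=XX^*-YY^*$ has norm at most $4x$ and has no entries with $\ell>4N$. Therefore \eqref{eq:tails} and \eqref{eq:Z} give
\begin{equation}\label{eq:scale}
|X_{(6N,12N]}|_0\le CN^\tau\bigl(|V_{>N}|_0+|X_{>N}|_0^2\bigr).
\end{equation}
Multiply \eqref{eq:scale} by $N^s$ and sum over $N=1,2,4,\dots$. Use the inequalities
$$
N^{\tau+1}|X_{>N}|_0\le|X^\circ|_{\tau+1},\qquad \sum_NN^r|A_{>N}|_0\le2|A^\circ|_r\quad(r\ge1).
$$
This bounds $|X_{>6}|_s$ by the right-hand side of \eqref{eq:apriori}. Finally, $|X_{(0,6]}|_0\le C|VX|_0\le 2C|V|_0$ by \eqref{eq:divide}.
\end{proof}

\begin{prop}\label{prop:general}
There is $\ve_*=\ve_*(a,\tau)>0$ with the following property. Let $\Ga=\alpha\Z$, $\alpha>0$. Let $\La_0$ be ordered and let $T=T^*$ obey $|T|_{2\tau+1}\le\ve_*$. For $0\le\mu\le1$, let $\La_\mu$ be the diagonal matrix on $\Ga^+$ which lists the eigenvalues of $\La_0-\mu T$ in increasing order, with multiplicity. Assume that every $\La_\mu$ is ordered. Then there is a unitary $X$ with $(\La_0-T)X=X\La_1$ and
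\begin{equation}\label{eq:general}
|X^\circ|_s\le C_s|T|_{s+\tau}\qquad\text{for all integers }s\ge\tau+1.
\end{equation}
\end{prop}

\begin{proof}
Consider pairs $(X,E)$, where $|X|_{\tau+1}<\infty$, $E$ is a bounded real diagonal matrix, and the entries of $\La=\La_0+E$ obey $\inf_\xi(\lambda_{\xi+\alpha}-\lambda_\xi)>\alpha/2$. Let $A$ be the matrix with zero diagonal such that $[\La,A]=(X^*TX)^\circ$. Then $A^*=-A$ and $|A|_{\tau+1}\le2\alpha^{-1}|X^*TX|_{\tau+1}$. Consider the differential equation
$$
\partial_\mu X=XA,\qquad \partial_\mu E=-\diag(X^*TX),\qquad X(0)=1,\quad E(0)=0.
$$
Its right-hand side is bounded and Lipschitz on bounded sets of such pairs. These bounds depend on $\alpha$, but they are used only for local existence and continuation.

Along the solution, $X$ is unitary. By \eqref{eq:length}, a matrix with finite norm $|\cdot|_1$ has a bounded commutator with $\La_0$, and so it acts boundedly on the domain of $\La_0$. On this domain,
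$$
\partial_\mu(X\La X^*)=X\bigl(-[\La,A]+\partial_\mu E\bigr)X^*=-T.
$$
Hence $X\La X^*=\La_0-\mu T$. The entries of $\La$ increase, so $\La=\La_\mu$. In particular $\lambda_{\xi+\alpha}-\lambda_\xi\ge\alpha$, and the solution continues within $[0,1]$ as long as $|X|_{\tau+1}$ stays bounded.

We have $[\La_\mu,X]=VX$ with $V=E+\mu T$, and $|V|_s\le2|T|_s$. Set $y=|X^\circ|_{\tau+1}$. As long as $y\le1$, Lemma~\ref{lem:apriori} applies and gives $y\le C(2|T|_{2\tau+1}+y^2)$. The function $y$ is continuous and vanishes at $\mu=0$. If $\ve_*$ is small, it follows that $y\le4C|T|_{2\tau+1}<1$ throughout. So the solution reaches $\mu=1$, and \eqref{eq:general} holds for $s=\tau+1$. For larger $s$ it follows from \eqref{eq:apriori} by induction.
\end{proof}

\section{Matrices Associated with the Periodic Benjamin--Ono Equation}\label{sec.3}

In this section $\Ga=\alpha\Z$. A \emph{potential} is a real, locally square integrable function $u=\sum_{\xi\in\Ga}\hat u(\xi)e^{i\xi x}$ with mean zero. Let $(f,g)$ denote the mean of $f\bar g$. We identify $\ell^2(\Ga^+)$ with the space of functions whose frequencies lie in $\Ga^+$. On this space let
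$$
T_u(\xi,\eta)=\hat u(\xi-\eta),\qquad L_u=D-T_u,\qquad Sf=e^{i\alpha x}f.
$$
The operator $L_u$ is self-adjoint on the domain of $D$. We write $\|u\|_{\kappa,s}=\|\hat u\|_{\kappa,s}$.

The following results are due to G\'erard and Kappeler \cite{GK}. The statement on smooth potentials is from \cite{GKT}. They are proved there for $\alpha=1$, and the general case follows by the scaling $u\mapsto\alpha u(\alpha^2t,\alpha x)$.

\begin{theorem}\label{th:GK}
$(1)$ The spectrum of $L_u$ consists of simple eigenvalues $\lambda_\xi$, $\xi\in\Ga^+$, listed in increasing order. For $\xi>0$ set $\lambda_\xi^-=\lambda_{\xi-\alpha}+\alpha$ and $\gamma_\xi=\lambda_\xi-\lambda_\xi^-$. Then $\gamma_\xi\ge0$, and
\begin{equation}\label{eq:GK1}
\lambda_\xi=\xi-\sum_{\eta>\xi}\gamma_\eta\quad(\xi\ge0),\qquad
\bigl((L_u-z)^{-1}1,1\bigr)=\frac1{\lambda_0-z}\prod_{\eta>0}\frac{\lambda_\eta^--z}{\lambda_\eta-z}.
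\end{equation}

$(2)$ There is a unique orthonormal eigenbasis $(f_\xi)$ with $(f_0,1)>0$ and $(f_\xi,Sf_{\xi-\alpha})>0$ for $\xi>0$. Set
\begin{equation}\label{eq:rho}
\rho_0=\prod_{\eta>0}\frac{\lambda_\eta^--\lambda_0}{\lambda_\eta-\lambda_0},\qquad
\rho_\xi=\frac1{\lambda_\xi-\lambda_0}\prod_{0<\eta\ne\xi}\frac{\lambda_\eta^--\lambda_\xi}{\lambda_\eta-\lambda_\xi}\quad(\xi>0).
\end{equation}
Then $(f_0,1)^2=\rho_0$. The Birkhoff coordinates $\zeta_\xi(u)=\rho_\xi^{-1/2}(1,f_\xi)$, $\xi>0$, obey $|\zeta_\xi|^2=\gamma_\xi$.

$(3)$ The map $u\mapsto\zeta(u)$ is a bijection from the potentials onto the sequences with $\sum\xi|\zeta_\xi|^2<\infty$. A potential is smooth if and only if $\zeta_\xi$ decays faster than every power of $\xi$.

$(4)$ The solution of \eqref{eq:BO} with a smooth potential as initial datum is global and smooth, and it obeys $\zeta_\xi(t)=e^{it\Omega_\xi}\zeta_\xi(0)$, where $\Omega_\xi=\xi^2-2\sum_\eta\min(\xi,\eta)\gamma_\eta$.
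\end{theorem}

Set $h_0=1$ and $h_\xi=Sf_{\xi-\alpha}$ for $\xi>0$. This is a second orthonormal basis, so the matrix $O_{\xi\eta}=(f_\eta,h_\xi)$ is unitary. It can be computed from $\zeta$. For $\xi>0$ set
\begin{equation}\label{eq:beta}
\beta_\xi=(\lambda_\xi^--\lambda_0)\prod_{0<\eta\ne\xi}\frac{\lambda_\eta-\lambda_\xi^-}{\lambda_\eta^--\lambda_\xi^-}.
\end{equation}
In formulas for matrix entries we use the convention $\zeta_0=1$. This entry is never counted in the norms of $\zeta$.

\begin{lemma}\label{lem:O}
For $\xi>0$ and $\eta\ge0$, we have
\begin{equation}\label{eq:O}
O_{0\eta}=\sqrt{\rho_\eta}\,\bar\zeta_\eta,\qquad O_{\xi\xi}=\sqrt{\beta_\xi\rho_\xi},\qquad
O_{\xi\eta}=\frac{\sqrt{\beta_\xi\rho_\eta}\,\zeta_\xi\bar\zeta_\eta}{\lambda_\eta-\lambda_\xi^-}\quad(\eta\ne\xi).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
\sum_\eta\lambda_\eta O_{\xi\eta}\overline{O_{\xi'\eta}}=\lambda_\xi^-\delta_{\xi\xi'},\qquad \xi,\xi'>0.
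\end{equation}
\end{lemma}

\begin{proof}
Set $b_\xi=(u,h_\xi)$. Since $S^*L_uS=L_u+\alpha$, we have $L_uh_\xi=\lambda_\xi^-h_\xi-\bar b_\xi h_0$ for $\xi>0$. Pairing with $h_{\xi'}$ gives \eqref{eq:energy}. Pairing with $f_\eta$ gives
\begin{equation}\label{eq:arrow}
(\lambda_\eta-\lambda_\xi^-)O_{\xi\eta}=-b_\xi O_{0\eta}.
\end{equation}
The Schur complement formula at the site $0$ reads
$$
\bigl((L_u-z)^{-1}1,1\bigr)^{-1}=-z-\sum_{\xi>0}\frac{|b_\xi|^2}{\lambda_\xi^--z}.
$$
Comparing residues with \eqref{eq:GK1}, we find $|b_\xi|^2=\gamma_\xi\beta_\xi$.

The first formula in \eqref{eq:O} restates part $(2)$ of Theorem~\ref{th:GK}. Let $\gamma_\xi>0$. Then \eqref{eq:arrow} with $\eta=\xi$, together with $O_{\xi\xi}>0$, gives $b_\xi=-\sqrt{\beta_\xi}\,\zeta_\xi$ and $O_{\xi\xi}=\sqrt{\beta_\xi\rho_\xi}$. Let $\gamma_\xi=0$. Then $b_\xi=0$, $h_\xi=f_\xi$ and $\beta_\xi\rho_\xi=1$, so the same two formulas hold. The last formula in \eqref{eq:O} now follows from \eqref{eq:arrow}.
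\end{proof}

Let $F(\xi,\eta)=\hat f_\eta(\xi)$ be the eigenvector matrix of $u$. Its decay controls the gaps.

\begin{lemma}\label{lem:gaps}
Let $s\ge0$, and assume that $\|u\|_{\kappa,s+\tau}\le M$ and $\|F\|_{\kappa,s+\tau}\le M$. Then
$$
\|\zeta(u)\|_{\kappa,s}\le\|F^\circ\|_{\kappa,s}+C_M\|u\|_{\kappa,s+\tau}.
$$
\end{lemma}

\begin{proof}
We have $O_{0\eta}=F(0,\eta)$ and $b_\xi=\sum_{\eta>0}\hat u(\eta)\overline{F(\eta-\alpha,\xi-\alpha)}$. In particular, $\|b\|_{\kappa,s+\tau}\le M\|u\|_{\kappa,s+\tau}$. By \eqref{eq:GK1}, for $\eta\ne\xi$,
$$
|\lambda_\eta-\lambda_\xi^-|\ge|\eta-\xi|\ge a\jb\xi^{-\tau}\jb\eta^{-\tau}.
$$
Hence, by unitarity and \eqref{eq:arrow},
$$
1-O_{\xi\xi}\le\sum_{\eta\ne\xi}|O_{\xi\eta}|^2\le a^{-2}M^2\jb\xi^{2\tau}|b_\xi|^2.
$$
Also $\gamma_\xi\le-\lambda_0\le\sup|u|\le M$. By \eqref{eq:arrow} with $\eta=\xi$,
$$
\gamma_\xi=|b_\xi||F(0,\xi)|+\gamma_\xi(1-O_{\xi\xi}).
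$$
Thus $|\zeta_\xi|\le|F(0,\xi)|+C_M\jb\xi^\tau|b_\xi|$. Summing over $\xi>0$ with the weight gives the claim.
\end{proof}

\begin{prop}\label{prop:perturb}
Let $u^0$ and $w$ be potentials, and let $F^0$ be the eigenvector matrix of $u^0$. Assume that $\|F^0\|_{\kappa,2\tau+1}^2\|w\|_{\kappa,2\tau+1}\le\ve_*$. Then, up to unimodular factors in the columns, the eigenvector matrix of $u^0+w$ is $F^0X$, where $X$ is unitary and
$$
\|X^\circ\|_{\kappa,s}\le C_s\|F^0\|_{\kappa,s+\tau}^2\|w\|_{\kappa,s+\tau}\qquad\text{for all integers }s\ge\tau+1.
$$
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:general} with $\La_0=(F^0)^*L_{u^0}F^0$ and $T=(F^0)^*T_wF^0$. The matrix $\La_\mu$ lists the eigenvalues of $L_{u^0+\mu w}$. It is ordered by \eqref{eq:GK1}.
\end{proof}

Unimodular factors in the columns do not affect any of our norms.

\section{Eigenfunctions Defined by a Linear System of Jump Relations}\label{sec.4}

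For large integers $q$, choose a nonzero $\oq\in q^{-1}\Z^\nu$ whose components differ from those of $\omega$ by at most $1/q$. Set $\omega^{(\infty)}=\omega$. For $q\le\infty$ define
$$
\xi_n=n\oq,\qquad \Ga_q=\{\xi_n:n\in\Z^\nu\},\qquad \ell(\xi)=\min\{|n|:\xi_n=\xi\}.
$$
For finite $q$ the group $\Ga_q$ is cyclic, and $\xi_n\ne0$ implies $|\xi_n|\ge1/q$. So, whenever $\xi_n\ne0$,
$$
a_0|n|^{-b_0}\le|n\omega|\le|\xi_n|+|n|/q\le\jb n|\xi_n|.
$$
\emph{Therefore \eqref{eq:length} holds for all $q\le\infty$ with the same constant} $a=\min(a_0,(1+\max|\omega_j|)^{-1})$.

For each $\xi\in\Ga_q^+$ choose one $n$ with $\xi_n=\xi$ and $|n|=\ell(\xi)$. Let $I_q$ be the set of chosen vectors, so that $I_\infty=I$. From now on we index by $I_q$ instead of $\Ga_q^+$. This does not change the norms of sequences. For $m,n\in I_q$ write $m\prec n$ if $\xi_m<\xi_n$. Since $\oq\to\omega$, we have the following property.

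\begin{itemize}
\item[(P)] On any fixed finite subset of $\Z^\nu$, for all large $q$, the set $I_q$ and its order coincide with $I$ and its order, and $\xi_n\ne0$ for $n\ne0$.
\end{itemize}

\begin{defi}
$(1)$ A datum is a pair $(q,\zeta)$, where $q\le\infty$, $\zeta$ is supported in $I_q\setminus\{0\}$, and $\|\zeta\|_\sigma<\infty$. For a datum set
$$
\gamma_n=|\zeta_n|^2,\qquad \lambda(\xi)=\xi-\sum_{k\succ0,\ \xi_k>\xi}\gamma_k,\qquad \lambda_n=\lambda(\xi_n),\qquad \lambda_n^-=\lambda_n-\gamma_n,
$$
with $\gamma_0=0$. Define $\rho_n$, $\beta_n$ and $O_{mn}$ by \eqref{eq:rho}, \eqref{eq:beta} and \eqref{eq:O}. Set $J=O-1$, extended by zero to $\Z^\nu\times\Z^\nu$.

$(2)$ Let $s\ge\sigma$. Data $(q_j,\zeta^j)$ converge to $(\infty,\zeta)$ in order $s$ if $q_j\to\infty$ and $\|\zeta^j-\zeta\|_s\to0$, with $\|\zeta\|_s<\infty$. The value $q_j=\infty$ is allowed.

$(3)$ The standard approximants of $\zeta\in\fh$ are the data $(q,\zeta^q)$, $q<\infty$, where $\zeta^q$ is the restriction of $\zeta$ to $I_q\cap I_+\cap\{|n|\le q\}$.
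\end{defi}

By (P), the standard approximants converge in every order $s$ for which $\|\zeta\|_s<\infty$. By Theorem~\ref{th:GK}, a datum with finite $q$ consists of the Birkhoff coordinates of a potential. The quantities just defined are then those of Section~\ref{sec.3}.

\begin{lemma}\label{lem:J}
Let $(q,\zeta)$ be a datum with $\|\zeta\|_\sigma\le M$.

$(1)$ The products $\rho_n,\beta_n$ converge to positive numbers, and
\begin{equation}\label{eq:Obound}
|O_{mn}|\le C_M\jb m^{2\tau}\jb n^{2\tau}|\zeta_m||\zeta_n|,\qquad m\ne n.
\end{equation}

$(2)$ The matrix $O$ is unitary and obeys \eqref{eq:energy}.

$(3)$ For $\kappa,r\ge0$, with $z=\|\zeta\|_{\kappa,r+2\tau+1}$,
\begin{equation}\label{eq:Jbound}
[J]_{\kappa,r}:=\sum_{m,n}\jb n\,e^{\kappa|m-n|}\jb{m-n}^r|J_{mn}|\le C_M\,z(1+z).
\end{equation}

$(4)$ If data converge in order $r+2\tau+1\ge\sigma$, then $\lambda_n$, $\rho_n$, $\beta_n$ converge for each fixed $n$, and $[J^j-J]_{0,r}\to0$.
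\end{lemma}

\begin{proof}
$(1)$ The intervals $\Delta_k=[\lambda_k^-,\lambda_k]$ have total length at most $M^2$. For $k\ne n$ they obey
\begin{equation}\label{eq:separation}
\dist(\Delta_k,\Delta_n)\ge|\xi_k-\xi_n|\ge a\jb{k-n}^{-\tau}.
\end{equation}
The factor with index $k$ in $\rho_n$ is $\exp\int_{\Delta_k}(\lambda_n-y)^{-1}dy$. In $\beta_n$ it is $\exp\int_{\Delta_k}(y-\lambda_n^-)^{-1}dy$. In both cases the integral is at most
\begin{equation}\label{eq:logfactor}
a^{-1}\gamma_k\jb{k-n}^\tau
\end{equation}
in absolute value. So the products converge and are positive.

For $|k|\ge|n|$ we have $\jb{k-n}\le2\jb k$. The product of these factors is therefore at most $C_M$. The intervals $\Delta_k$ with $|k|<|n|$ are disjoint and lie at distance at least $\delta=a(2\jb n)^{-\tau}$ from $\Delta_n$. Only those on one side of $\Delta_n$ give factors larger than $1$. Hence their product is at most $\exp\int_\delta^{\delta+M^2}dy/y=1+M^2/\delta$. For $n\ne0$ the prefactors obey
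$$
(\lambda_n-\lambda_0)^{-1}\le a^{-1}\jb n^\tau,\qquad \lambda_n^--\lambda_0\le a^{-1}\jb n+M^2.
$$
Thus $\rho_n,\beta_n\le C_M\jb n^{2\tau}$. Now \eqref{eq:Obound} follows from \eqref{eq:O} and \eqref{eq:separation}.

$(2)$ Let data converge in order $\sigma$. By (P), $\lambda_n$ and $\lambda_n^-$ converge for each $n\in I$. By \eqref{eq:logfactor}, the tails of the products are uniformly close to $1$. So $\rho_n$, $\beta_n$ and $O_{mn}$ converge as well. For finite $q$, the assertions in $(2)$ were proved in Section~\ref{sec.3}. For $q=\infty$, use the standard approximants and pass to the limit in the entries of $O^*O=1$, $OO^*=1$ and \eqref{eq:energy}. The tails of these sums are uniformly small by \eqref{eq:Obound}.

$(3)$ Since $0<O_{nn}\le1$, unitarity gives
\begin{equation}\label{eq:diagJ}
|J_{nn}|\le1-O_{nn}^2\le\sum_{m\ne n}|O_{mn}|.
\end{equation}
So it suffices to estimate the terms with $m\ne n$. In these terms at most one index is $0$, and \eqref{eq:Obound} gives \eqref{eq:Jbound}.

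$(4)$ Convergence of the individual entries was shown in the proof of $(2)$. The majorants supplied by \eqref{eq:Obound} and \eqref{eq:diagJ} have uniformly small tails in the norm $[\,\cdot\,]_{0,r}$.
\end{proof}

Let $\cB$ be the Banach space of sequences $d$ on $\Z^\nu$ with $\|d\|_{\cB}=\sum\jb n|d_n|<\infty$. For a datum and $\theta\in\T^\nu$, consider the system
\begin{equation}\label{eq:system}
d_n=\sum_{m}J_{mn}\,e^{i(m-n)\theta}\Bigl(1+\sum_{k\prec m}d_k\Bigr),\qquad d\in\cB.
\end{equation}
We write it as $d=K(\theta)d+e(\theta)$. By \eqref{eq:Jbound}, $K(\theta)$ is a norm convergent sum of rank one operators. In particular it is compact.

By a \emph{jump function} we mean a function of $\xi\in\R$ of the form $c+\sum_{\xi_k\le\xi}c_k$, where $k\in I_q$ and $\sum|c_k|<\infty$. Such a function is right continuous. It is determined by its jumps and its value for $\xi<0$. Products of jump functions are jump functions.

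\begin{lemma}\label{lem:vanish}
The operator $1-K(\theta)$ is invertible for every datum and every $\theta$.
\end{lemma}

\begin{proof}
Replacing $\zeta_n$ by $e^{in\theta}\zeta_n$ multiplies $J_{mn}$ by $e^{i(m-n)\theta}$. So we may assume $\theta=0$. By compactness, it suffices to show that $d=K(0)d$ implies $d=0$. Set
$$
g(\xi)=\sum_{\xi_k\le\xi}d_k,\qquad g_n=g(\xi_n),\qquad g_n^-=g(\xi_n-0).
$$
Then $g_0^-=0$ and $d_n=\sum_mg_m^-J_{mn}$. All sums below converge absolutely, because $[J]_{0,1}<\infty$ and $|\lambda_n|\le C\jb n$.

The identity $OO^*=1$ reads
$$
J_{mn}+\overline{J_{nm}}+\sum_pJ_{mp}\overline{J_{np}}=0.
$$
Multiply by $g_m^-\overline{g_n^-}$ and sum over $m,n$. This gives $\sum_n(|g_n|^2-|g_n^-|^2)=0$. Since $|g|^2$ is a jump function vanishing for $\xi<0$, we conclude that $g(+\infty)=0$. Consequently, as $\xi\to+\infty$,
\begin{equation}\label{eq:gdecay}
|g(\xi)|\le\sum_{\xi_k>\xi}|d_k|=O(1/\xi).
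\end{equation}

For $m,n\ne0$, the identity \eqref{eq:energy} reads
$$
\gamma_m\delta_{mn}+\lambda_nJ_{mn}+\lambda_m\overline{J_{nm}}+\sum_p\lambda_pJ_{mp}\overline{J_{np}}=0.
$$
Multiply again by $g_m^-\overline{g_n^-}$. Since $g_0^-=0$, we may sum over all $m,n\in I_q$. We obtain
$$
\sum_n\bigl(\lambda_n|g_n|^2-\lambda_n^-|g_n^-|^2\bigr)=0.
$$
The left-hand side is the sum of the jumps of $\lambda(\xi)|g(\xi)|^2$. This function vanishes for $\xi<0$, and it tends to zero at $+\infty$ by \eqref{eq:gdecay}. Since $\lambda(\xi)-\xi$ is a jump function, the distributional derivative of $\lambda|g|^2$ consists of these jumps and of $|g|^2d\xi$. Therefore $\int|g|^2d\xi=0$. By right continuity $g=0$, and so $d=0$.
\end{proof}

Let $d(\theta)$ be the solution of \eqref{eq:system}. If $r$ is an integer and $\|\zeta\|_{r+2\tau+1}<\infty$, then $K$ and $e$ are of class $C^r$ by \eqref{eq:Jbound}. Hence $d\in C^r(\T^\nu;\cB)$. This always applies with $r=\tau+2$.

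\begin{defi}\label{def:Psi}
For a datum $(q,\zeta)$ set
$$
G(\xi,\theta)=1+\sum_{k\in I_q,\ \xi_k\le\xi}d_k(\theta),\qquad G_\infty(\theta)=1+\sum_kd_k(\theta),
$$
$$
\Psi_q(\zeta)=-i\,\overline{G_\infty}\;\oq\cdot\nabla G_\infty,\qquad \Psi=\Psi_\infty.
$$
\end{defi}

It follows from \eqref{eq:O} and \eqref{eq:system} that
\begin{equation}\label{eq:equivariance}
\Psi_q(\zeta)(\theta+\theta')=\Psi_q\bigl((e^{in\theta}\zeta_n)_n\bigr)(\theta').
\end{equation}

\begin{lemma}\label{lem:periodic}
Let $(q,\zeta)$ be a datum with $q<\infty$, and let $u$ be the potential with Birkhoff coordinates $\zeta$. Then
$$
f_n(x)=e^{i\xi_nx}G(\xi_n,\oq x),\quad h_n(x)=e^{i\xi_nx}G(\xi_n-0,\oq x),\quad u(x)=\Psi_q(\zeta)(\oq x).
$$
Its eigenvector matrix obeys
\begin{equation}\label{eq:Ffromd}
\|F\|_{0,s}\le1+\sum_{p\in\Z^\nu}\jb p^s\|\hat d(p)\|_{\cB}.
\end{equation}
\end{lemma}

\begin{proof}
Set $g_n=e^{-i\xi_nx}f_n$ and $g_n^-=e^{-i\xi_nx}h_n$. Then $g_0^-=1$. For $m\ne0$, we have $g_m^-=g_{m'}$, where $m'$ is the predecessor of $m$ in $I_q$. Hence
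$$
g_m^-=1+\sum_{k\prec m}(g_k-g_k^-).
$$
The expansion $f_n=\sum_mO_{mn}h_m$ becomes
$$
g_n-g_n^-=\sum_mJ_{mn}e^{i(\xi_m-\xi_n)x}g_m^-.
$$
Each $g_m^-$ has $L^2$ norm one, so $\sum_{m,n}\jb n|J_{mn}||g_m^-(x)|<\infty$ for almost every $x$. For such $x$, the sequence $g_n(x)-g_n^-(x)$ belongs to $\cB$ and solves \eqref{eq:system} with $\theta=\oq x$. By Lemma~\ref{lem:vanish} it equals $d(\oq x)$. This proves the formulas for $f_n$ and $h_n$. Taking Fourier coefficients and using $\ell(\xi_p)\le|p|$, we get \eqref{eq:Ffromd}.

The eigenvalue equation says that $Dg_n+(\xi_n-\lambda_n)g_n-ug_n$ has no frequencies in $[-\xi_n,\infty)$. As $\xi_n\to\infty$, we have $\xi_n-\lambda_n\to0$, and $g_n$ tends to $g_\infty=G_\infty(\oq x)$ in $C^1$. Thus $Dg_\infty=ug_\infty$. Since $u$ is real, $|g_\infty|$ is constant. The constant is $1$, because the $g_n$ are normalized. So $u=\overline{g_\infty}Dg_\infty$.
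\end{proof}

\section{Passage from Periodic to Quasi-Periodic Potentials}\label{sec.5}

\begin{prop}\label{prop:limit}
Let $r\ge\tau+2$ be an integer, and let $(q_j,\zeta^j)$ converge to $(\infty,\zeta)$ in order $r+2\tau+1$. Then the following statements hold.

$(1)$ $d^j\to d$ in $C^r(\T^\nu;\cB)$, and $\Psi_{q_j}(\zeta^j)\to\Psi(\zeta)$ in $C^{r-1}(\T^\nu)$.

$(2)$ For each $n\in I$, the functions $G^j(n\omega^{(q_j)},\cdot)$ and $G^j(n\omega^{(q_j)}-0,\cdot)$ converge in $C^r(\T^\nu)$ to $G(n\omega,\cdot)$ and $G(n\omega-0,\cdot)$.

$(3)$ If the $q_j$ are finite, then the eigenvector matrices obey $\sup_j\|F^j\|_{0,r-\nu-1}<\infty$.
\end{prop}

\begin{proof}
The functionals $\phi_m^j(d)=\sum_{k\prec m}d_k$, formed with $I_{q_j}$ and its order, have norm at most $1$ on $\cB$. Fix $m\in I$. By (P), the coefficients of $\phi_m^j-\phi_m$ vanish on any given finite set when $j$ is large. Because of the weight in the definition of $\cB$, this implies $\phi_m^j\to\phi_m$ in norm.

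Combining this with part $(4)$ of Lemma~\ref{lem:J}, we see that $K^j\to K$ and $e^j\to e$ in $C^r$, with respect to the operator norm and the norm of $\cB$. By Lemma~\ref{lem:vanish} and compactness of $\T^\nu$, the inverse $(1-K(\theta))^{-1}$ is uniformly bounded. This proves $(1)$ and $(2)$. Part $(3)$ follows from $(1)$ and \eqref{eq:Ffromd}.
\end{proof}

Taking $q_j=\infty$, we see that $\Psi$ is continuous from $\fh$ to $C^{\tau+1}$ and from $\cS$ to $C^\infty$. For finite $q$, Lemma~\ref{lem:periodic} and \eqref{eq:equivariance} show that $\Psi_q(\zeta)$ is real and has mean zero on every line $\theta+\oq\R$. So it is real and has mean zero on $\T^\nu$. In the limit we get $\Psi(\fh)\subset C_0^{\tau+1}$.

\begin{lemma}\label{lem:recognize}
For all large $q<\infty$, let $u^q$ be a continuous potential with frequencies in $\Ga_q$. Assume that $\sup_q\|\zeta(u^q)\|_{\sigma+1}<\infty$. Assume also that $u^q(x)\to U(\omega x)$ for every $x$, where $U$ is continuous on $\T^\nu$. Then $U=\Psi(\zeta)$ for some $\zeta\in\fh$, and
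$$
\|\zeta\|_{\kappa,s}\le\limsup_{q\to\infty}\|\zeta(u^q)\|_{\kappa,s}\qquad\text{for all }\kappa,s\ge0.
$$
\end{lemma}

\begin{proof}
A subsequence of $\zeta(u^q)$ converges in the norm $\|\cdot\|_\sigma$. Its limit $\zeta$ is supported in $I_+$ by (P), and it obeys the stated bounds by Fatou's lemma. Along this subsequence, Lemma~\ref{lem:periodic} and Proposition~\ref{prop:limit} give $u^q(x)\to\Psi(\zeta)(\omega x)$. The line $\omega\R$ is dense in $\T^\nu$, so $U=\Psi(\zeta)$.
\end{proof}

For a real function $W$ on $\T^\nu$ with mean zero and $\|W\|_0<\infty$, let $W^{[q]}$ be the function $W(\oq x)$ minus its mean. This is a potential with frequencies in $\Ga_q$. By the definition of $\ell$ and by (P),
\begin{equation}\label{eq:restrict}
\|W^{[q]}\|_{\kappa,s}\le\|W\|_{\kappa,s},\qquad W^{[q]}(x)\to W(\omega x)\quad\text{for every }x.
\end{equation}

We also record the standard uniqueness argument.

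\begin{lemma}\label{lem:unique}
Two solutions of \eqref{eq:BO} on an interval containing $t=0$ coincide if they have the same initial data.
\end{lemma}

\begin{proof}
Let $W=U_1-U_2$ and $R=\omega\cdot\nabla\bigl((U_1+U_2)W\bigr)$. Then $R$ is continuous in $t$ with values in $L^2(\T^\nu)$. By \eqref{eq:BOF}, $\partial_t|\hat W(n)|^2=-2\operatorname{Re}\hat R(n)\overline{\hat W(n)}$. Summing over $n$ and integrating by parts, we get
$$
\frac d{dt}\int W^2=-2\int RW=-\int W^2\,\omega\cdot\nabla(U_1+U_2).
$$
Gronwall's inequality gives $W=0$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec.6}

\begin{proof}[Proof of Theorem C]
We use the following consequence of (P). Suppose that $A^q\to A$ in $C^{\nu+1}(\T^\nu)$, and hence in the norm $\|\cdot\|_0$. Then, for fixed $m$, the Fourier coefficient of $x\mapsto A^q(\oq x)$ at the frequency $m\oq$ tends to $\hat A(m)$.

Take the standard approximants of $\zeta$, and apply Proposition~\ref{prop:limit} with $r=\tau+2\ge\nu+2$. For $n\in I$ set $\Phi_n(\theta)=e^{in\theta}G(n\omega,\theta)$ and $\varphi_n=\hat\Phi_n$. By Lemma~\ref{lem:periodic} and the preceding observation, the relations satisfied by the periodic eigenfunctions pass to the limit. Thus $\varphi_n$ is supported in $I$, the $\varphi_n$ are orthonormal, and $L_U\varphi_n=\lambda_n\varphi_n$. In the same way, with the normalized inner product of $L^2(\T^\nu)$,
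\begin{equation}\label{eq:normalization}
(1,\Phi_n)=\sqrt{\rho_n}\,\zeta_n,\qquad \bigl(G(n\omega,\cdot),G(n\omega-0,\cdot)\bigr)=O_{nn}>0,\qquad n\in I.
\end{equation}

To prove completeness, fix $m\in I$. For large finite $q$ we have $\sum_n|F^q(m,n)|^2=1$. By part $(3)$ of Proposition~\ref{prop:limit},
$$
\sum_n\jb n|F^q(m,n)|\le\jb m\|F^q\|_{0,1}\le C\jb m.
$$
So we may pass to the limit and obtain $\sum_n|\varphi_n(m)|^2=1$. Hence every coordinate vector lies in the closed span of the $\varphi_n$. Finally, $|\varphi_n(m)|\le\delta_{mn}+\|\hat d(m-n)\|_{\cB}$, and $d$ is smooth if $\zeta\in\cS$. This proves $(1)$.

The function $\lambda(\xi)$ is strictly increasing and right continuous, and the points $n\omega$, $n\in I$, are dense in $[0,\infty)$. Therefore $\spec L_U$ is the closure of $\lambda([0,\infty))$, which is the set in $(2)$. For $\xi\ge0$, its part below $\lambda(\xi)$ has measure
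$$
\lambda(\xi)-\lambda_0-\sum_{0<k\omega\le\xi}\gamma_k=\xi.
$$
This proves the last statement in $(2)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Continuity of $\Psi$ was shown after Proposition~\ref{prop:limit}. To prove injectivity, assume that $\Psi(\zeta)=\Psi(\zeta')$. By part $(2)$ of Theorem C, $|\zeta_n|=|\zeta_n'|$ for all $n$. So $\lambda_n$, $\rho_n$ and $O_{nn}$ are the same for both data. Consider the jump function
$$
\chi(\xi)=\bigl(G'(\xi,\cdot),G(\xi,\cdot)\bigr),
$$
where $G'$ corresponds to $\zeta'$. It equals $1$ for $\xi<0$. The eigenvalues are simple, so $G'=\chi G$ and $|\chi|=1$ at all points $\xi=n\omega$, $n\in I$. By density, the same holds for the left limits at these points. The second relation in \eqref{eq:normalization} now gives $\chi(n\omega)\overline{\chi(n\omega-0)}=1$. Thus $\chi$ has no jumps, and $\chi\equiv1$. The first relation in \eqref{eq:normalization} gives $\zeta=\zeta'$.

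$(a)$ Let $(q,\zeta^q)$ be the standard approximants. Define $\Omega_n^q$ by \eqref{eq:Omega}, with $\oq,\zeta^q$ in place of $\omega,\zeta$. Set
$$
U^q(t)=\Psi_q\bigl((e^{it\Omega_n^q}\zeta_n^q)_n\bigr).
$$
By \eqref{eq:equivariance}, Lemma~\ref{lem:periodic} and Theorem~\ref{th:GK}, the function $U^q(t,\theta+\oq x)$ is a smooth periodic solution of \eqref{eq:BO} for each $\theta$. Take its Fourier coefficient at the frequency $n\oq$, multiply by $e^{-in\theta}$, and average over $\theta$. This shows that $U^q$ obeys \eqref{eq:BOF} with $\oq$ in place of $\omega$.

We have $\Omega_n^q\to\Omega_n$ for each $n$. So, whenever $t_q\to t$, the data $(q,(e^{it_q\Omega_n^q}\zeta_n^q)_n)$ converge in order $\sigma$ to $(\infty,(e^{it\Omega_n}\zeta_n)_n)$. By Proposition~\ref{prop:limit}, $U^q(t)\to U(t)$ in $C^{\tau+1}$, locally uniformly in $t$. Hence $U$ obeys \eqref{eq:BOF}. It is the only solution with these initial data, by Lemma~\ref{lem:unique}.

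$(b)$ The map $(\vartheta_n)\mapsto(e^{i\vartheta_n}\zeta_n)$ is continuous from the compact group $\T^{I_+}$ into $\fh$, and into $\cS$ if $\zeta\in\cS$. So $U(t)$ is a continuous function on this group, evaluated along the one-parameter subgroup $\vartheta_n=t\Omega_n$. Similarly, by \eqref{eq:equivariance},
$$
u(t,x)=\Psi\bigl((e^{i(t\Omega_n+x\,n\omega)}\zeta_n)_n\bigr)(0).
$$
Both functions are therefore almost periodic.

$(c)$ Let $U^0=\Psi(\zeta^0)$ with $\zeta^0\in\cS$. Let $u^{0,q}$ be the potentials corresponding to the standard approximants of $\zeta^0$, and let $F^{0,q}$ be their eigenvector matrices. By Lemma~\ref{lem:periodic} and Proposition~\ref{prop:limit}, $u^{0,q}(x)\to U^0(\omega x)$ for every $x$, and
$$
M_s:=\sup_q\bigl(\|u^{0,q}\|_{0,s}+\|F^{0,q}\|_{0,s}\bigr)<\infty\qquad\text{for every }s.
$$
Let $W\in C_0^\infty$ obey $\|W\|_\sigma<\ve:=\ve_*M_{2\tau+1}^{-2}$, and set $u^q=u^{0,q}+W^{[q]}$. By \eqref{eq:restrict}, Proposition~\ref{prop:perturb} applies with $\kappa=0$. Together with Lemma~\ref{lem:gaps}, it bounds $\|\zeta(u^q)\|_s$, for each integer $s\ge1$, in terms of $s$, $M_{s+2\tau}$ and $\|W\|_{s+2\tau}$ only. By Lemma~\ref{lem:recognize}, $U^0+W=\Psi(\zeta)$, where $\zeta\in\cS$ obeys the same bounds. This proves that $\cU$ is open in the stated sense.

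Now let $W_j\to0$ in $C_0^\infty$. By these bounds, the sequence $\Psi^{-1}(U^0+W_j)$ is bounded in $\cS$, and hence precompact. Since $\Psi$ is continuous and injective, its only limit point is $\zeta^0$. So $\Psi^{-1}$ is continuous on $\cU$.

$(d)$ Replacing $m$ by $-m$ and reflecting $v$ if necessary, we may assume that $\alpha=m\omega>0$. For $j\ge1$, let $\zeta_{jm}$ be the Birkhoff coordinate with index $j\alpha$ of the potential $v(\alpha x)$. Let $\zeta_n=0$ for all other $n\in I_+$. Then $\zeta\in\cS$, by part $(3)$ of Theorem~\ref{th:GK}.

If $\zeta_n=0$, then $\beta_n\rho_n=1$, so the row and the column of $J$ with index $n$ vanish. On the set $\{0,m,2m,\dots\}$, the matrix $O$ of the datum $(\infty,\zeta)$ is the matrix of Lemma~\ref{lem:O} for $v(\alpha x)$. Hence the proof of Lemma~\ref{lem:periodic} applies, with this set in place of $I_q$ and with $\omega$ in place of $\oq$. It gives $\Psi(\zeta)(\omega x)=v(\alpha x)$ for all $x$. Thus $\Psi(\zeta)(\theta)=v(m\theta)$.
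\end{proof}

\begin{proof}[Proof of Theorem B]
$(1)$ Set $s'=s+\sigma$ and $u^q=U^{[q]}$. By \eqref{eq:restrict}, if $\ve_0\le\ve_*$, then Proposition~\ref{prop:perturb} applies with $u^0=0$, $F^0=1$ and $w=u^q$. It gives
$$
\|(F^q)^\circ\|_{\kappa,s'+\tau}\le C_s\|U\|_{\kappa,s'+2\tau}\le1,
$$
provided $\ve_0$ is small. Here we used $s'+2\tau\le s+2\sigma$. Lemma~\ref{lem:gaps} with $M=2$ yields
$$
\|\zeta(u^q)\|_{\kappa,s'}\le C\|U\|_{\kappa,s+2\sigma}.
$$
Since $s'\ge\sigma+1$, the claim follows from Lemma~\ref{lem:recognize}.

$(2)$ Iterating \eqref{eq:system} gives the sum over trajectories
\begin{equation}\label{eq:trajectories}
G_\infty(\theta)-1=\sum_{k\ge1}\ \sum_{\substack{m_1,n_1,\dots,m_k,n_k\in I\\ n_j\prec m_{j+1},\ 1\le j<k}}\ \prod_{j=1}^kJ_{m_jn_j}e^{i(m_j-n_j)\theta},
\end{equation}
which is valid when $[J]_{0,0}<1$. Since $s+2\tau+2\le s+\sigma$, the estimate \eqref{eq:Jbound} with $M=1$ gives
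$$
[J]_{\kappa,s+1}\le C'\|\zeta\|_{\kappa,s+\sigma}\le1/2,
$$
provided $\ve_0$ is small. The weight $e^{\kappa|n|}\jb n^{s+1}$ is submultiplicative. So the $k$-th term of \eqref{eq:trajectories} has norm $\|\cdot\|_{\kappa,s+1}$ at most $[J]_{\kappa,s+1}^k$. Therefore $\|G_\infty-1\|_{\kappa,s+1}\le2[J]_{\kappa,s+1}\le1$. By Definition~\ref{def:Psi},
$$
\|\Psi(\zeta)\|_{\kappa,s}\le a^{-1}\|G_\infty\|_{\kappa,s}\|G_\infty-1\|_{\kappa,s+1}\le4a^{-1}C'\|\zeta\|_{\kappa,s+\sigma}.
$$
We take for $C$ the larger of the constants found in $(1)$ and $(2)$, and then fix $\ve_0$.

$(3)$ By $(1)$, $U(0)=\Psi(\zeta)$, so parts $(a)$ and $(b)$ of Theorem A apply. The flow does not change the numbers $|\zeta_n|$. Hence $(2)$ applies at every time, with the same right-hand side.
\end{proof}

\end{document}
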